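# On classification of higher rank Anosov actions by homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove topological classification results for $\mathbb Z^k$ actions by homeomorphisms of connected, locally connected compact metric spaces, when many elements are expansive and have the shadowing property. If no two weights of the action are opposite and the resonances between weights are triangular, then the space is an infranilmanifold and the action is affine. As an application we show that a transitive action whose nontrivial elements are all Anosov has rank less than the dimension of the space, and that the maximal rank occurs only on tori. We assume no differentiability, no manifold structure and no pinching.

## 1. Introduction

Much of the topological dynamics of an Anosov diffeomorphism follows from two properties, expansivity and shadowing. A homeomorphism of a compact metric space with these two properties is called *(topologically) Anosov*, and the system is also called a *Smale space*. Subshifts of finite type and solenoids provide many examples. On a *Peano continuum*, that is, a connected and locally connected compact metric space, the only known examples are the hyperbolic affine automorphisms of infranilmanifolds.

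**Topological classification problem.** *Is every Anosov homeomorphism of a Peano continuum conjugate to a hyperbolic affine automorphism of an infranilmanifold?*

For diffeomorphisms this is the classical conjecture of Anosov and Smale. It holds on infranilmanifolds [F, Man], in codimension one [F, New], under a pinching condition [BM], and under polynomial global product structure [H]. Nekrashevych [Nek] extended the pinching and codimension one theorems to Peano continua.

More is known when the map belongs to a *smooth* action of a higher rank group. Abelian actions on infranilmanifolds were classified in [RW]. On general manifolds there are the results of [KSp, KSa, DX, SV, DSVX], and recently [LM] for lattices. These works obtain the algebraic model from one of two sources:

- a Hölder continuous derivative, which gives Lyapunov exponents, normal forms and invariant geometric structures;
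- homogeneous structures on the leaves, which are taken as axioms in the topological parts of [SV, DSVX].

Neither is available for an action by homeomorphisms, or even by $C^1$ diffeomorphisms. In this paper we solve the classification problem for a class of higher rank actions defined in purely topological terms.

Throughout, $X$ is a Peano continuum with more than one point, and $\alpha$ is an action of $\mathbb Z^k$, $k\ge2$, by homeomorphisms of $X$. We call $\alpha$ *totally Anosov* if the rays through its Anosov elements are dense in $\mathbb R^k$, and *transitive* if some Anosov element is topologically transitive.

We will show that such an action has finitely many *weights*. These are linear functionals on $\mathbb R^k$, defined up to positive multiples, which replace the Lyapunov exponents. The action is *totally nonsymplectic* (TNS) if no two weights are negatively proportional. It is *triangular* if the weights can be numbered so that
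$$\chi_l=s\chi_i+t\chi_j,\quad s,t>0,\quad i\ne j\qquad\Longrightarrow\qquad l<\max(i,j).$$
Both conditions hold, for example, when $k\ge 3$ and any three weights are linearly independent.

**Theorem 1.** *Let $\alpha$ be transitive, totally Anosov, TNS and triangular. Then $X$ is homeomorphic to an infranilmanifold, and $\alpha$ is conjugate to an action by affine automorphisms.*

In maximal rank no assumption on the weights is needed. The next statement is a topological analogue of the rank bound in Dirichlet's unit theorem. Here $\dim$ denotes covering dimension.

**Theorem 2.** *Suppose that $\alpha$ is transitive and that every nonzero element of $\mathbb Z^k$ is Anosov. Then $k\le\dim X-1$. If equality holds, then $X$ is a torus and $\alpha$ is conjugate to an affine action.*

The problem for a single homeomorphism remains open. For TNS actions that are not triangular we prove global product structure (Theorem 3 below), but not the classification.

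The proof has three steps. We first construct the weights and the corresponding leaves, and show that the action rescales each leaf by its weight up to a subexponential error. We then obtain global product structure by crossing the walls of the Weyl chambers one at a time. Finally we prove that the deck group has polynomial growth. As in [BM, H, Nek], Gromov's theorem [G] then supplies the algebraic structure.

For smooth actions, subexponential estimates on the walls are due to Fisher, Kalinin and Spatzier [FKS] on nilmanifolds, and to Damjanović and Xu [DX] on general manifolds. The technique of using them to bound the distortion of holonomies, and hence to get polynomial bounds, appears in [DX, §7.2] for jointly integrable foliations. Paths along coarse Lyapunov leaves and their rearrangement are used in [KNT, SV]. Our weights are closely related to the nonexpansive half-spaces of Boyle and Lind [BL].

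## 2. Setting and statements

### 2.1. Anosov homeomorphisms

We write $ax$ for $\alpha(a)x$, $a^n$ for $\alpha(na)$, and $a(x,y)=(ax,ay)$. For an Anosov element $a$ fix a small expansivity constant $\delta_a=\delta_{-a}$, and put
$$x\sim_a y\iff d(a^nx,a^ny)\le\delta_a\ \text{ for all }n\ge0 .$$
We use the following standard facts, cf. [AH], [R, Ch. 7].

- **(S1)** $d(a^nx,a^ny)\to0$ as $n\to\infty$, uniformly over pairs with $x\sim_ay$.
- **(S2)** For close points $x,y$ there is a unique point $[x,y]_a$ with $x\sim_a[x,y]_a$ and $y\sim_{-a}[x,y]_a$. It depends continuously on $(x,y)$.
- **(S3)** $\dim X<\infty$ (Mañé [M]).

The letter $B$ always denotes a finite nonempty set of Anosov elements. We write $x\sim_By$, and call the pair *$B$-related*, if $x\sim_by$ for all $b\in B$.

### 2.2. Weights

**Definition.** A nonzero linear functional $\chi$ on $\mathbb R^k$ is a *weight* of $\alpha$ if, for every $B$ on which $\chi$ is negative, there are arbitrarily close distinct $B$-related points. Positively proportional weights are identified. The components of the complement of the kernels of the weights are the *Weyl chambers*.

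For an affine Anosov action the weights are the Lyapunov functionals, up to positive multiples.

### 2.3. Global product structure

Let $f$ be Anosov. Following [Nek], a *splitting* of $(X,f)$ is a covering map $\pi:Y^u\times Y^s\to X$ with two properties:

- it maps each $Y^u\times\{s\}$ homeomorphically onto an unstable leaf, and each $\{u\}\times Y^s$ homeomorphically onto a stable leaf, with their leaf topologies;
- it respects the local product structure: $\pi(u',s')=[\pi(u',s),\pi(u,s')]_f$ for $(u',s')$ near $(u,s)$.

**Theorem 3.** *If $\alpha$ is transitive, totally Anosov and TNS, then each of its Anosov elements has a splitting.*

In particular, if one element of such an action is a $C^1$ Anosov diffeomorphism of a closed manifold, then the universal cover of the manifold is homeomorphic to Euclidean space.

We will use the following result.

**Theorem 2.1** (Nekrashevych [Nek]). *If an Anosov homeomorphism of a Peano continuum has a splitting whose deck group is virtually nilpotent, then it is conjugate to a hyperbolic affine automorphism of an infranilmanifold.*

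### 2.4. Examples

A maximal free abelian group of units in a totally real field of degree $n\ge3$ acts on $\mathbb T^n$ and gives equality in Theorem 2. Its weights $\chi_1,\dots,\chi_n$ satisfy only the relation $\sum\chi_i=0$.

For $n\ge5$, the induced action on a free two-step nilmanifold has weights $\chi_i$ and $\chi_i+\chi_j$. It is TNS, and it is triangular if the sums are listed first. So Theorem 1 allows resonances and nonabelian models. It also allows Jordan blocks.

Local connectedness cannot be omitted, as the action of $\times2,\times3$ on the solenoid dual to $\mathbb Z[1/6]$ shows. Omitting the TNS condition would amount to solving the rank one problem for transitive maps, since $(f,\mathrm{id})$ and $(\mathrm{id},f)$ generate a totally Anosov action on $X\times X$.

## 3. Preliminaries

From now on $\alpha$ is transitive and totally Anosov. The meaning of "close" may depend on the finitely many group elements under discussion.

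### 3.1. Local relations

By (S1) and uniform continuity, if $x\sim_ay$ and $d(x,y)$ is small, then $\sup_{n\ge0}d(a^nx,a^ny)$ is small. Hence $\sim_B$ is an equivalence relation among sufficiently close points. By commutativity, any given $g\in\mathbb Z^k$ sends close $B$-related pairs to $B$-related pairs, and satisfies $g[x,y]_a=[gx,gy]_a$ for close $x,y$.

**Lemma 3.1.** *Let $a$ be Anosov. If $x\sim_By$ are close and $z=[x,y]_a$, then $x\sim_{B\cup\{a\}}z$ and $z\sim_{B\cup\{-a\}}y$.*

*Proof.* Let $b\in B$. The points $b^nx,b^ny$ stay close for $n\ge0$. By induction $b^nz=[b^nx,b^ny]_a$, and this point is close to both of them. ∎

For $B=\{b_1,\dots,b_r\}$ and close points $x,y$, define $y_0=y$, $y_j=[x,y_{j-1}]_{b_j}$ and $p_B(x,y)=y_r$. The map $p_B$ is continuous. We have $p_B(x,y)\sim_Bx$, and $p_B(x,y)=y$ if $y\sim_Bx$.

Close points of a Peano continuum are joined by small paths. Applying $p_B(x,\cdot)$, we see that close $B$-related points are joined by small paths of $B$-related points.

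### 3.2. Global relations

Choose $b\in B$, and choose $\eta>0$ so small that $b^{\pm1}$ send $\eta$-close $B$-related pairs to $B$-related pairs. Put
$$K=\{(x,y):x\sim_By,\ d(b^nx,b^ny)\le\eta\text{ for all }n\ge0\},\qquad W_B=\bigcup_{n\ge0}b^{-n}K .$$
The compact sets $b^nK$ decrease to the diagonal, and each contains all sufficiently close $B$-related pairs.

A subset of $W_B$ is *bounded* if it lies in some $b^{-n}K$. We give $W_B$ the inductive limit topology. The pairs in $K$ with $\sup_{n\ge 0}d(b^nx,b^ny)<\eta$ form an open set, which contains $b^nK$ for large $n$. So $W_B$ is locally compact, and a sequence converges in $W_B$ exactly when it is bounded and converges in $X\times X$.

**Lemma 3.2.**

1. *Suppose that $c$ is Anosov and that close $B$-related pairs satisfy $\sim_c$. If $E\subset W_B$ is bounded and $\delta>0$, then $c^nE$ consists of $\delta$-close $B$-related pairs for all large $n$.*
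2. *$W_B$ is an $\alpha$-invariant equivalence relation with path connected classes. The action and the composition of pairs preserve boundedness. Sufficiently close pairs in a given bounded set are $B$-related.*
3. *If close $B'$-related pairs are $B$-related, then $W_{B'}\subset W_B$, and bounded sets remain bounded. In particular the choices of $b$ and $\eta$ do not matter.*
4. *Let $a$ be Anosov. For $(x,z)\in W_B$ there is a unique $y$ with $(x,y)\in W_{B\cup\{a\}}$ and $(y,z)\in W_{B\cup\{-a\}}$. These two pairs depend continuously on $(x,z)$, and stay bounded when $(x,z)$ does.*

*Proof.* (1) Take $r$ so large that the pairs in $b^rK$ satisfy $\sim_c$ and stay very close under $c^n$, $n\ge0$. By induction they remain $B$-related, and by (S1) they tend uniformly to the diagonal. If $E\subset b^{-q}K$, now apply the fixed map $b^{-q-r}$.

(2) Given $g$, both $gb^nK$ and the composition $b^nK\circ b^nK$ lie in $K$ for large $n$. Paths are obtained by applying $b^{-n}$ to the small paths of §3.1. The last assertion holds because $b^{-n}$ preserves $\sim_B$ on close pairs.

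(3) With the obvious notation, $b'^nK'\subset K$ for large $n$. Use (2).

(4) Put $y=b^{-n}[b^nx,b^nz]_a$ with $n$ large, and use Lemma 3.1. The same $n$ works on a whole bounded set. By (1), any point with the required properties is given by this formula for large $n$. ∎

We write $S_a=W_{\{a\}}$ and $U_a=W_{\{-a\}}$. Their classes $S_a(x)$ and $U_a(x)$ are the stable and unstable leaves of $a$, with the usual leaf topologies.

## 4. Weights and subexponential estimates

**Proposition 4.1.** *The action has finitely many weights $\chi_1,\dots,\chi_m$, where $1\le m\le\dim X$, and none vanishes at an Anosov element. Put*
$$N(B)=\{i:\chi_i<0\text{ on }B\}.$$
*There are relations $W_i$, each of the form $W_B$, and symmetric functions $\tau_i:W_i\to\mathbb Z\cup\{-\infty\}$ with the following properties.*

1. *$W_B$ depends only on $N(B)$, and increases with $N(B)$ in the sense of Lemma 3.2(3). It is generated by the $W_i$ with $i\in N(B)$, and equals $W_i$ if $N(B)=\{i\}$.*
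2. *A subset of $W_i$ is bounded if and only if $\tau_i$ is bounded above on it. Also $d(x,y)\to0$ uniformly as $\tau_i(x,y)\to-\infty$. For some constant $c_0$,*
$$\tau_i(x,z)\le\max\{\tau_i(x,y),\tau_i(y,z)\}+c_0. \tag{4.1}$$
3. *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $g\in\mathbb Z^k$ and all $(x,y)\in W_i$ with $x\ne y$,*
$$|\tau_i(gx,gy)-\tau_i(x,y)-\chi_i(g)|\le\varepsilon\|g\|+C_\varepsilon. \tag{4.2}$$

We call a pair in $W_i$ a *leg of type $i$*, and $\tau_i$ its *size*. Size plays the role of the logarithm of length. A *chain* is a finite sequence of points in which consecutive points form legs.

*Proof.* **Step 1: a dimension bound.** Let $A=(a_1,\dots,a_r)$ be a list of Anosov elements. For $\sigma\in\{\pm1\}^r$ put $\sigma A=\{\sigma_1a_1,\dots,\sigma_ra_r\}$. Call $\sigma$ *active* if there are arbitrarily close distinct $\sigma A$-related points. We claim that at most $\dim X$ sign vectors are active.

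Let $E_\sigma$ be the invariant set of points $x$ that are not isolated in $\{y:y\sim_{\sigma A}x\}$. Suppose $x\sim_{\sigma A}y$ are close and distinct. For $x'$ near $x$, apply $p_{\sigma A}(x',\cdot)$ to a small path from $x'$ to $y$. The resulting path starts at $x'$ and ends near $y$, so $x'\in E_\sigma$.

Thus $E_\sigma$ is open, and it is nonempty when $\sigma$ is active. By transitivity it is then dense. Choose $x$ lying in $E_\sigma$ for every active $\sigma$.

For active $\sigma$ let $Q_\sigma$ be a small arc of points $\sigma A$-related to $x$. For the other $\sigma$ put $Q_\sigma=\{x\}$. For a sign vector $\omega$ of length $j<r$, define by downward induction
$$Q_\omega=\{[z,y]_{a_{j+1}}:y\in Q_{(\omega,+)},\ z\in Q_{(\omega,-)}\}.$$
By Lemma 3.1 its points are related to $x$ for each of $\omega_1a_1,\dots,\omega_ja_j$. From $w=[z,y]_{a_{j+1}}$ we recover $y=[x,w]_{a_{j+1}}$ and $z=[w,x]_{a_{j+1}}$. So $Q_\omega$ is homeomorphic to $Q_{(\omega,+)}\times Q_{(\omega,-)}$.

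Therefore $X$ contains a cube whose dimension is the number of active vectors. This proves the claim.

**Step 2: the leaves.** By (S3) we can fix $A$ with the largest possible number $m$ of active vectors. Split a close pair successively by the brackets of $a_1,\dots,a_r$. This joins its two points by a sequence of short steps, one $\sigma A$-related step for each $\sigma$. Steps with inactive $\sigma$ are trivial, so $m\ge1$.

Append any Anosov element $b$ to $A$. If $\sigma$ is active, then at least one of $(\sigma,+)$ and $(\sigma,-)$ is active, by Lemma 3.1. By maximality exactly one is. Consequently:

$(*)$ either all close $\sigma A$-related pairs satisfy $\sim_b$, or all satisfy $\sim_{-b}$.

Number the active vectors $\sigma^1,\dots,\sigma^m$. Define $W_i=W_{\sigma^iA}$, using an element $a\in\sigma^iA$ and a set $K$ as in §3.2, and put
$$\tau_i(x,y)=\inf\{n\in\mathbb Z:a^n(x,y)\in K\}.$$
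Assertion (2) follows from the definitions and from the inclusion $a^{c_0}K\circ a^{c_0}K\subset K$, valid for large $c_0$.

**Step 3: linearity.** Fix $i$. Let $\kappa(g)$ be the supremum of $\tau_i(gx,gy)-\tau_i(x,y)$ over nontrivial legs. It is finite, because $g$ commutes with $a$ and $gK$ is bounded. It is subadditive, and $\kappa(g+a)=\kappa(g)-1$.

Hence $\lambda(g)=\lim_n\kappa(ng)/n$ exists. It extends to a continuous, subadditive, positively homogeneous function on $\mathbb R^k$ satisfying
$$\lambda(v+ta)=\lambda(v)-t\qquad(t\in\mathbb R).$$

If the first alternative in $(*)$ holds for $b$, then Lemma 3.2(1) gives $b^nK\subset aK$ for large $n$, so $\lambda(b)<0$. In the other case $\lambda(-b)<0$. Since Anosov directions are dense,
$$\min\{\lambda(v),\lambda(-v)\}\le0\quad\text{for all }v.$$
Apply this to $v+ta$, where $t=\frac12(\lambda(v)-\lambda(-v))$. Both values of $\lambda$ then equal $\frac12(\lambda(v)+\lambda(-v))$, which is nonnegative by subadditivity. So $\lambda$ is odd, and therefore linear.

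Put $\chi_i=\lambda$. Expanding $g$ in a basis of $\mathbb Z^k$ gives $\kappa(g)\le\chi_i(g)+\varepsilon\|g\|+C_\varepsilon$. Applied to $g$ and $-g$, this is (4.2).

We have also shown that $\chi_i(b)\ne0$ for Anosov $b$, and that its sign decides the alternative in $(*)$. In particular $\chi_i$ determines $\sigma^i$. So no two of the $\chi_i$ are positively proportional, and $N(\sigma^iA)=\{i\}$.

**Step 4: conclusion.** Split a close pair as in Step 2. By Lemma 3.1 it is $B$-related if and only if each step is. By $(*)$ and expansivity, this means that the steps with types outside $N(B)$ are trivial. Together with Lemma 3.2 this proves (1).

Each $\chi_i$ is thus a weight. If $\chi\neq0$ is not a positive multiple of any $\chi_i$, choose Anosov elements $b_i$ with $\chi(b_i)<0<\chi_i(b_i)$. Then $N(\{b_1,\dots,b_m\})$ is empty, so $\chi$ is not a weight. ∎

## 5. Exchanging two legs

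In Sections 5–7 we assume that $\alpha$ is TNS. Then any two distinct weights are linearly independent.

**Lemma 5.1.** *Let $i\ne j$. List the indices of the weights in the closed cone spanned by $\chi_i,\chi_j$ in angular order, as $i=l_0,l_1,\dots,l_p=j$. Let $(x,y)$ be a leg of type $j$, and $(y,z)$ a leg of type $i$. Then there is a unique chain from $x$ to $z$ with successive types $l_0,\dots,l_p$. The old and new chains lie in one class of some $W_B$.*

*Suppose $\tau_i(y,z)\le s$ and $\tau_j(x,y)\le t$, where $s,t\ge1$. Then:*

1. *every new leg has size at most $C_*(s+t)$;*
2. *for every $\varepsilon>0$, the new leg of type $i$ has size at most $s+\varepsilon(s+t)+C'_\varepsilon$.*

*The constants do not depend on the legs or on $s,t$.*

*Proof.* If $\chi_l$ is outside the cone, there is an Anosov element at which $\chi_i,\chi_j$ are negative and $\chi_l$ is positive. So we can choose $B$ with $N(B)=\{l_0,\dots,l_p\}$. Then $(x,z)\in W_B$.

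For $q<p$, choose an Anosov element at which $\chi_{l_q}$ is negative and $\chi_{l_{q+1}},\dots,\chi_{l_p}$ are positive. Applying Lemma 3.2(4) with these elements in turn gives the chain and its uniqueness. It also shows that the new sizes are bounded above when the old ones are. By uniqueness the construction commutes with the action.

Let $0<\varepsilon\le1$. By linear independence there is $g\in\mathbb Z^k$, with $\|g\|=O(s+t)$, such that
$$\chi_i(g)=-s-\varepsilon(s+t)+O(1),\qquad\chi_j(g)=-t-\varepsilon(s+t)+O(1).$$
By (4.2), used with a small multiple of $\varepsilon$, the images under $g$ of the two old legs have sizes bounded above in terms of $\varepsilon$ alone. The same then holds for the images of the new legs.

Apply $-g$. The new leg of type $l$ has size at most
$$-\chi_l(g)+\varepsilon(s+t)+O_\varepsilon(1).$$
Taking $\varepsilon=1$ gives (1). Taking $l=i$ gives (2), with $2\varepsilon$ in place of $\varepsilon$. ∎

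We call this operation an *exchange*. Estimate (2) is the essential one: moving a leg along another leg increases its size by an arbitrarily small fraction of the sizes involved, plus a constant.

## 6. Proof of Theorem 3

### 6.1. Crossing a wall

For an Anosov element $a$ let
$$P_a=\{(x,y,z):(x,y)\in U_a,\ (y,z)\in S_a\},$$
with the topology induced from $U_a\times S_a$. We call $x,z$ the *endpoints* of a triple and $y$ its *corner*.

**Lemma 6.1.** *Suppose that two continuous maps from a connected space to $P_a$ have the same endpoints everywhere, and agree at one point. Then they are equal.*

*Proof.* Suppose $(x,y,z)$ and $(x,y',z)$ are both near a given triple. Then $(y,y')$ is a close pair lying in fixed bounded subsets of $U_a$ and $S_a$. By Lemma 3.2(2) and expansivity, $y=y'$. So the set where the two maps agree is open as well as closed. ∎

Call two Anosov elements *adjacent* if exactly one weight has different signs at them. By the TNS condition, distinct weights have distinct kernels. A generic path in $\mathbb R^k$ crosses these kernels one at a time, and every Weyl chamber contains an Anosov element. So any two chambers are connected by a sequence of adjacent elements. The space $P_a$ depends only on the chamber of $a$.

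**Lemma 6.2.** *For Anosov elements $a,a'$ there is a homeomorphism $P_a\to P_{a'}$ that preserves endpoints and fixes the constant triples.*

*Proof.* We may assume that $a,a'$ are adjacent, with $\chi_i(a)>0>\chi_i(a')$. By Lemma 3.2(4) and Proposition 4.1(1):

- a pair in $U_a$ splits uniquely into a pair in $U_{a'}$ followed by a pair in $W_i$;
- a pair in $S_{a'}$ splits uniquely into a pair in $W_i$ followed by a pair in $S_a$.

So $P_a$ and $P_{a'}$ are both homeomorphic to the space of quadruples whose successive pairs lie in $U_{a'}$, $W_i$ and $S_a$. ∎

### 6.2. Construction of the splitting

Fix an Anosov element $f$, and write $U=U_f$ and $S=S_f$. Lemma 6.2 gives a homeomorphism $\Theta:P_f\to P_{-f}$. For $y\in U(x)$ and $z\in S(x)$ define $\langle y,x,z\rangle$ by
$$\Theta(y,x,z)=(y,\langle y,x,z\rangle,z).$$
This point lies in $S(y)\cap U(z)$.

Leaves are connected, so we can apply Lemma 6.1. Comparing $\Theta(x,x,z)$ with $(x,z,z)$, and $\Theta(y,x,x)$ with $(y,y,x)$, gives
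$$\langle x,x,z\rangle=z,\qquad\langle y,x,x\rangle=y.$$
Now put $w=\langle y,x,z\rangle$. As functions of $z$, the triples $\Theta(x,y,w)$ and $(x,z,w)$ agree at $z=x$. As functions of $y$, the triples $\Theta(w,z,x)$ and $(w,y,x)$ agree at $y=x$. Hence
$$\langle x,y,w\rangle=z,\qquad\langle w,z,x\rangle=y.$$
It follows that $z\mapsto\langle y,x,z\rangle$ is a homeomorphism $S(x)\to S(y)$, and that $y\mapsto\langle y,x,z\rangle$ is a homeomorphism $U(x)\to U(z)$.

Fix $o\in X$ and define
$$\tilde X=U(o)\times S(o),\qquad\pi(y,z)=\langle y,o,z\rangle .$$
We have just seen that $\pi$ maps the factors homeomorphically onto leaves. It remains to check that it is a covering that respects the local product structure.

Let $w\in X$. Its local stable and unstable sets are locally connected near $w$, being factors of an open subset of $X$. So $w$ has a small open neighborhood $R=[V^u,V^s]_f$, where $V^u\subset U(w)$ and $V^s\subset S(w)$ are connected and open.

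Suppose $\pi(y,z)=w$, and put
$$Y=\{y':\pi(y',z)\in V^u\},\qquad Z=\{z':\pi(y,z')\in V^s\}.$$
For $(y',z')\in Y\times Z$, both $\pi(y',z')$ and $[\pi(y',z),\pi(y,z')]_f$ are corners of triples in $P_{-f}$ with endpoints $\pi(y',z)$ and $\pi(y,z')$. Both triples vary continuously, and they agree at $(y,z)$. By Lemma 6.1,
$$\pi(y',z')=[\pi(y',z),\pi(y,z')]_f\qquad\text{on }Y\times Z.$$

So $\pi$ maps $Y\times Z$ homeomorphically onto $R$. The set $R$ is a rectangle of the same kind around each of its points, so every point of $\pi^{-1}(R)$ lies in such a sheet. Since $R$ is connected, two sheets are equal or disjoint. Thus $\pi$ is a covering, and Theorem 3 is proved. ∎

### 6.3. Lifting the leaves

**Lemma 6.3.** *The deck group $\Gamma$ of $\pi$ is finitely generated and acts transitively on the fibers. Every loop in a class of $W_B$ lifts to loops in $\tilde X$.*

*Proof.* Consider any splitting $\pi'$ of $(X,f)$, and a point $(u,s)$ over $x$. The map
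$$(u',s')\mapsto(x,\pi'(u',s),\pi'(u',s'))$$
is a bijection onto the triples in $P_f$ that start at $x$. It is continuous: covering a path from $s$ to $s'$ by finitely many product neighborhoods shows that the stable pair is locally bounded.

By Lemma 6.1, a loop at $x$ therefore lifts to a loop at $(u,s)$ if and only if its unique lift to $P_f$, starting at $(x,x,x)$ with first endpoint fixed, is closed. This condition depends neither on the splitting nor on $(u,s)$.

Apply the lifting criterion for coverings, first to $\pi$ with two base points and then to the splittings $\pi$ and $g\circ\pi$. We find that $\Gamma$ is transitive on fibers, and that each $g\in\mathbb Z^k$ lifts to a homeomorphism of $\tilde X$. The group $\Gamma$ acts properly and cocompactly on a connected space, so it is finitely generated.

Finally, a loop in a class of $W_B$ is bounded. For $b\in B$ and large $n$, its image under $b^n$ lies in an evenly covered set. Since $b$ lifts to a homeomorphism, the original loop has closed lifts. ∎

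Lifting paths now defines $\Gamma$-invariant relations $\tilde W_B$ on $\tilde X$, whose classes project bijectively onto the classes of $W_B$. A lifted leg is given the size of its projection. Lemma 5.1 holds on $\tilde X$, because an exchange takes place inside one class of some $W_B$.

For the same reason the bijections of Lemma 6.2 lift, and preserve endpoints in $\tilde X$. The lifted leaves of $f$ are the factors of $\tilde X$. We conclude:

$(**)$ For every Anosov element $a$ and all $x,z\in\tilde X$, there is exactly one corner $y\in\tilde U_a(x)\cap\tilde S_a(z)$.

## 7. Polynomial growth and the proof of Theorem 1

We now assume that $\alpha$ is also triangular, and number the weights accordingly. An exchange of legs of types $i$ and $j$ then creates intermediate legs only of types less than $\max(i,j)$. All chains in this section lie in $\tilde X$.

### 7.1. Ordering a chain

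A chain is *$a$-ordered* if its legs with $\chi_l(a)>0$ precede those with $\chi_l(a)<0$.

**Lemma 7.1.** *Let $a$ be Anosov. A chain with types at most $t$ can be made $a$-ordered by exchanges, without creating types greater than $t$. The number of exchanges is bounded in terms of the number of legs.*

*Proof.* Let $a,a'$ be adjacent, with $\chi_i(a)>0>\chi_i(a')$. In an $a$-ordered chain, move the legs of type $i$ to the end of the first part, beginning with the last of them. The intermediate legs created have weights positive at $a$ and different from $\chi_i$, so these weights are positive at $a'$. The result is $a'$-ordered.

Symmetrically, an $a'$-ordered chain can be made $a$-ordered. Hence we can pass between any two chambers.

Now use induction on the number of legs. Order all legs but the last for an element at which the weight of the last leg is negative. The whole chain is then ordered for that element, and we pass to $a$. ∎

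Let $H_t$ be the equivalence relation on $\tilde X$ generated by $\tilde W_1,\dots,\tilde W_t$. Thus $H_0$ is the diagonal, and $H_m=\tilde X\times\tilde X$.

**Lemma 7.2.** *If $(x,z)\in H_t$, then $H_{t-1}(x)\cap\tilde W_t(z)$ is a single point.*

*Proof.* In a chain from $x$ to $z$, move all legs of type $t$ to the end. The legs created have types less than $t$, so the intersection is nonempty.

Suppose $(p,q)\in H_{t-1}\cap\tilde W_t$. Choose adjacent $a,a'$ with $\chi_t(a)>0>\chi_t(a')$. By Lemma 7.1 there is an $a$-ordered chain from $p$ to $q$ with no leg of type $t$. It is also $a'$-ordered, so the corner in $(**)$ is the same for $a$ and $a'$.

On the other hand $(p,q)\in\tilde W_t$, so this corner is $q$ for $a$ and $p$ for $a'$. Hence $p=q$. ∎

### 7.2. Shortening a chain

**Proposition 7.3.** *For each $t$ there is $C_t$ with the following property. Suppose two points are joined by a chain of at most $N$ legs, with types at most $t$ and sizes at most $T$, where $N,T\ge1$. Then they are joined by a chain of at most $t$ legs, with types at most $t$ and sizes at most $C_t(T+\log N)$.*

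*Proof.* We use induction on $t$, the case $t=0$ being trivial. Let $x_0,\dots,x_N$ be the chain, and put $L=T+\log N$. By Lemma 7.2 we can define
$$\{p(n,r)\}=H_{t-1}(x_n)\cap\tilde W_t(x_r),\qquad0\le n,r\le N.$$
In particular $p(n,n)=x_n$. Put
$$D=\max\Big\{L,\ \max_{n,r}\tau_t\big(p(n,r),x_r\big)\Big\}.$$
We will prove $D=O(L)$. The constants below do not depend on the chain.

*Varying $r$.* If $(x_r,x_{r+1})$ has type $t$, then $p(n,r)=p(n,r+1)$. Otherwise exchange the two legs of the chain $p(n,r),x_r,x_{r+1}$. The new chain ends with a leg of type $t$, and its other legs have lower types. By Lemma 7.2 its last leg starts at $p(n,r+1)$.

Lemma 5.1(1) now shows that $p(n,r)$ and $p(n,r+1)$ are joined by at most $m$ legs of lower types and sizes at most $2C_*D$. Concatenate these chains and use the induction hypothesis. Since $D\ge1+\log N$, there is a constant $C'$ such that:

$(\dagger)$ any two points $p(n,r)$ and $p(n,r')$ are joined by at most $t-1$ legs of lower types and sizes at most $C'D$.

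*Varying $n$.* If $(x_n,x_{n+1})$ has type less than $t$, then $p(n,r)=p(n+1,r)$. Otherwise take the chain given by $(\dagger)$ from $p(n,r)$ to $p(n,n)=x_n$, and append the leg $(x_n,x_{n+1})$.

Move this last leg to the front. This takes at most $m$ exchanges, each with one of the original legs from $(\dagger)$. By Lemma 7.2, the first leg of the resulting chain is $(p(n,r),p(n+1,r))$.

By Lemma 5.1(2), each exchange replaces a size bound $s$ for the moving leg by
$$(1+\varepsilon)s+\varepsilon C'D+C'_\varepsilon.$$
Fix $\varepsilon$ with $m(1+\varepsilon)^m\varepsilon C'\le\frac12$. Then
$$\tau_t\big(p(n,r),p(n+1,r)\big)\le\tfrac12D+O(T).$$

*Conclusion.* The points $p(n,r)$ and $p(r,r)=x_r$ are joined by at most $N$ such legs. Merging them in pairs by (4.1) gives
$$\tau_t\big(p(n,r),x_r\big)\le\tfrac12D+O(T)+c_0\lceil\log_2N\rceil .$$
Therefore $D\le\frac12D+O(L)$, and so $D=O(L)$.

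The required chain goes from $x_0$ to $p(N,0)$ by one leg of type $t$, and then to $p(N,N)=x_N$ by $(\dagger)$. ∎

### 7.3. Proof of Theorem 1

Fix $\tilde o$ over $o$, and a finite generating set of $\Gamma$. Let $\gamma$ have word length at most $N$, where $N\ge2$.

The points $\tilde o$ and $\gamma\tilde o$ are joined by $O(N)$ legs of bounded size. By Proposition 7.3 they are joined by at most $m$ legs of size $O(\log N)$. By Lemmas 7.1 and 5.1(1), they are joined by an $f$-ordered chain with a bounded number of legs, still of size $O(\log N)$.

Let $\tilde y_\gamma$ be the corner of this chain, and put $y_\gamma=\pi(\tilde y_\gamma)$. By (4.2) and Proposition 4.1(2), there is $n=O(\log N)$, independent of $\gamma$, such that
$$d(f^jy_\gamma,f^jo)\le\tfrac12\delta_f\qquad\text{for all }|j|\ge n. \tag{7.1}$$

The point $y_\gamma$ determines $\gamma$. Indeed, $\tilde y_\gamma$ is its only lift in $\tilde U_f(\tilde o)$, and $\gamma\tilde o$ is the only lift of $o$ in $\tilde S_f(\tilde y_\gamma)$.

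Partition $X$ into $q$ sets of diameter at most $\delta_f$. By (7.1) and expansivity, $y_\gamma$ is determined by its itinerary at the times $|j|<n$. So the ball of radius $N$ in $\Gamma$ has at most $q^{2n}=N^{O(1)}$ elements.

By Gromov's theorem [G], a finitely generated group of polynomial growth is virtually nilpotent. Theorem 2.1 therefore identifies $X$ with an infranilmanifold on which $f$ is a hyperbolic affine map.

Every $g\in\mathbb Z^k$ lifts to the canonical finite nilmanifold cover, where it conjugates one lift of $f$ to another. A topological conjugacy between hyperbolic affine automorphisms of a nilmanifold is affine [W]. Hence the whole action is affine. ∎

**Remark 7.4.** Triangularity was used only to restrict the types of the nontrivial legs created by an exchange. So the conclusion of Theorem 1 also holds, for any TNS configuration of weights, if all intermediate legs in Lemma 5.1 are trivial. This is the topological form of the joint integrability assumption in [KSa, DX].

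## 8. The maximal rank case

In this section every nonzero element is Anosov, and the TNS condition is not assumed.

We recall some facts about an Anosov homeomorphism of $X$, cf. [R, Ch. 7], [RS].

- If it is nonwandering, then it is mixing, because $X$ is connected.
- If it is mixing, its entropy $h$ is positive and $e^h$ is the spectral radius of a nonnegative integer matrix.
- If it is mixing, it has a unique measure of maximal entropy $\mu$. This measure has full support. On small rectangles $\mu=\mu^u\times\mu^s$, where the measures on unstable and stable leaves are invariant under local holonomies.

The measure of maximal entropy of a transitive element is $\alpha$-invariant, by uniqueness. So every nonzero element is nonwandering, and hence mixing.

**Lemma 8.1.** *There is $c>0$ such that $\max_i\chi_i(a)\ge c$ for all $a\in\mathbb Z^k\setminus\{0\}$.*

*Proof.* Every nonzero lattice point lies in one of finitely many Weyl chambers, so it suffices to treat one chamber $\mathcal C$. Fix $f\in\mathcal C\cap\mathbb Z^k$, with its measures $\mu,\mu^u,\mu^s$, and put $J=\{i:\chi_i(f)>0\}$.

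Each $g\in\mathbb Z^k$ preserves $\mu$ and the local product structure of $f$. It therefore multiplies $\mu^u$ by a locally constant factor. Since $X$ is connected, this factor is a constant $e^{\ell(g)}$, and $\ell$ is additive.

Let $a\in\mathcal C\cap\mathbb Z^k$. It has the same stable and unstable leaves as $f$. So for small $\delta$, every $(n,\delta)$-Bowen ball of $a$ has $\mu$-measure comparable to $e^{-n\ell(a)}$. Hence $\ell(a)$ is the topological entropy of $a$. In particular $e^{\ell(a)}>1$ is an algebraic integer, and none of its conjugates has larger modulus.

The lattice points of $\mathcal C$ generate $\mathbb Z^k$. Finitely many of them already do, so all the numbers $e^{\ell(g)}$ lie in one number field. That field contains only finitely many algebraic integers whose conjugates all have modulus at most $2$. Thus
$$\inf\{\ell(a):a\in\mathcal C\cap\mathbb Z^k\}>0. \tag{8.1}$$

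Next suppose that $\chi_i(g)>0$ for all $i\in J$. By Lemma 3.2(1), $g^{-n}$ maps a local unstable set of $f$ into another one for all large $n$. These sets have uniformly bounded $\mu^u$-measure, so $\ell(g)\ge0$.

By Farkas' lemma, $\ell=\sum_{i\in J}c_i\chi_i$ with $c_i\ge0$. Together with (8.1), this proves the lemma. ∎

*Proof of Theorem 2.* Suppose that $v\ne0$ and $\chi_i(v)\le0$ for all $i$. By Dirichlet's approximation theorem there are nonzero lattice points arbitrarily close to the ray through $v$. This contradicts Lemma 8.1.

So the weights positively span $(\mathbb R^k)^*$. With Proposition 4.1 we obtain
$$k+1\le m\le\dim X.$$

Suppose now that $\dim X=k+1$, so that $m=k+1\ge3$. Up to scale there is exactly one linear relation between the weights, and all its coefficients are positive. Therefore no two weights are opposite, and none lies in the open cone spanned by two others. Theorem 1 applies, and we may assume that $\alpha$ is an affine action on an infranilmanifold of dimension $m$.

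A finite index subgroup of $\mathbb Z^k$ lifts to an action by automorphisms of the nilpotent Lie algebra. It has $m$ distinct weights, so all its Lyapunov spaces are lines. A nonzero bracket of two of these lines would produce a weight in the open cone of two others. Hence the Lie algebra is abelian, and $X$ is a flat manifold.

A smaller finite index subgroup centralizes the finite holonomy group. The fixed space of a holonomy element is then a rational subspace invariant under this subgroup. The Lyapunov functionals on it sum to zero, so it is either $\{0\}$ or the whole space.

The first case is impossible, since a Euclidean isometry whose linear part fixes no nonzero vector has a fixed point. So the holonomy group is trivial, and $X$ is a torus. ∎
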